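\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fs}{\mathfrak S}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title{The least prime factor of polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We pass both limits of the linear sieve for every irreducible polynomial $f$ of degree $d\geq 2$ with no fixed prime divisor. For some $c=c(d)>0$, infinitely many values $f(n)$ have no prime factor below $n^{1/2+c}$, and the classical upper bound for the number of prime values holds with $2-c$ in place of $2$.
\end{abstract}

\section{Introduction}

Let $f\in\Z[X]$ be irreducible of degree $d$. Write $\rho(b)$ for the number of roots of $f$ modulo $b$, and assume that $\rho(p)<p$ for all primes $p$. Bateman and Horn \cite{bh} predict that $\pi_f(x)$, the number of $n\leq x$ with $|f(n)|$ prime, is asymptotic to $\fs x/(d\log x)$, where
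$$\fs=\prod_p\left(1-\frac{\rho(p)}{p}\right)\left(1-\frac1p\right)^{-1}.$$
No case with $d\geq2$ is known, but sieve methods give two approximations. Let $S(x,z)$ count the $n\leq x$ for which $f(n)$ has no prime factor below $z$. The linear sieve of Jurkat and Richert \cite{jr} shows that
\begin{equation}\label{oldlower}
S(x,x^{1/2-\epsilon})\gg \frac{x}{\log x}
\end{equation}
for each $\epsilon>0$, and Selberg's sieve (see \cite[Chapter 5]{hr}) shows that
\begin{equation}\label{oldupper}
\pi_f(x)\leq (2+o(1))\frac{\fs x}{\log x}.
\end{equation}
Both proofs use only the distribution of $f(n)$ to moduli less than $x$. By Selberg's parity examples, that information cannot improve either the exponent $\frac12$ or the constant $2$.

It is a long-standing problem to go beyond these limits. When $d=1$, a value with no prime factor below $x^{1/2+c}$ is prime, so passing the first limit amounts to Dirichlet's theorem. When $d=2$, both limits are passed by the bilinear estimates of Iwaniec \cite{iwaniecquad} for $X^2+1$ and Lemke Oliver \cite{lo} for general quadratics; see also de la Bret\`eche and Drappeau \cite{bd}. For $d\geq3$ we know of no polynomial for which either limit has been passed. We treat all degrees.

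\begin{thm}\label{lowerthm}
For each $d\geq2$ there is a $c>0$ with the following property. If $f$ is as above and $x$ is large in terms of $f$ then
$$S(x,x^{1/2+c})\geq c\,\frac{\fs x}{\log x}.$$
In particular, infinitely many values $f(n)$ have no prime factor below $n^{1/2+c}$.
\end{thm}

\begin{thm}\label{upperthm}
Under the same hypotheses, and with the same $c$, we have
$$\pi_f(x)\leq(2-c)\frac{\fs x}{\log x}.$$
\end{thm}

The closest earlier work concerns the largest prime factor of $f(n)$. By counting certain divisors slightly larger than $x$, Heath-Brown \cite{hb} proved that $n^3+2$ has a prime factor above $n^{1+c}$ for a positive proportion of $n$. Dartyge and Maynard \cite{dm} and Ermoshin \cite{ermoshin}, among others, extended this to further quartics and cubics. Very recently Hu \cite{hu} and Lee \cite{lee} independently obtained such a result in every degree.

The divisors counted by Lee have a very special shape: one large prime times many small primes of nearly equal size. They make up a tiny part of the moduli occurring in a sieve of level $x^{1+c}$. We therefore leave the level of the main sieve unchanged and examine the terms which it discards. Rosser's sieve is an identity, in which a sum of non-negative boundary terms is normally dropped. These terms are negligible in Selberg's examples. We find a family of boundary terms whose moduli have Lee's shape, and bound it from below by a second sieve. This second sieve uses moduli just larger than $x$, and the resulting gain is enough for both theorems.

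The key estimate is Lemma \ref{bilinear}. Its proof follows Lee's \cite[Section 3]{lee}: the parametrisation of roots in Lemma \ref{param}, and the application of Cauchy's inequality within residue classes, are his. We need a version with an additional modulus, to accommodate the second sieve, so we give all the details. The differencing in Section \ref{shortsec} is the $q$-analogue of van der Corput's method, as used in \cite{gr,hb,lee}. The use of exponential sums to improve a sieve bound goes back to Motohashi \cite{motohashi}, and recovering discarded terms is familiar from Harman's sieve \cite{harman}.

The gain is very small. Our argument allows $c=\exp(-Cd^4)$ with $C$ absolute, and we have not tried to optimise this. It does not improve Richert's theorem \cite{richert} that $f(n)$ infinitely often has at most $d+1$ prime factors.

Throughout, $d\geq2$ and the leading coefficient $a$ of $f$ is taken to be positive. We write $e(y)=e^{2\pi iy}$ and $e_b(y)=e(y/b)$. A bar on an integer inside $e_b$ denotes its inverse modulo $b$. Implied constants may depend on $f$ and on the integer $J$ introduced below.

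\section{Rosser's Sieve}

Let $P(z)=\prod_{p<z}p$ and $V(z)=\prod_{p<z}(1-\rho(p)/p)$. We have $\rho(p)\leq d$, and the prime ideal theorem gives
\begin{equation}\label{mertens}
\sum_{p\leq y}\frac{\rho(p)}p=\log\log y+C_f+O\left(\frac1{\log y}\right)
\end{equation}
and
$$V(z)=\frac{e^{-\gamma}\fs}{\log z}\left(1+O\left(\frac1{\log z}\right)\right).$$
Thus $\rho(b)/b$ satisfies the hypothesis of the linear sieve.

Given a level $D$, write each $b|P(z)$ as $p_1\ldots p_k$ with $p_1>\ldots>p_k$, and consider the conditions
\begin{equation}\label{rosser}
p_1\ldots p_{r-1}p_r^3<D.
\end{equation}
Let $\mathcal D^+$ be the set of $b$ satisfying (\ref{rosser}) for all odd $r\leq k$. Let $\mathcal B^+$ be the set of $b$ with $k$ odd for which (\ref{rosser}) holds for all odd $r<k$ but fails for $r=k$. Define $\mathcal D^-$ and $\mathcal B^-$ in the same way with ``even'' in place of ``odd'', requiring $k\geq2$ in $\mathcal B^-$. We write $p(b)=p_k$.

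\begin{lem}\label{sieve}
Let $\xi_n\geq0$ be a finitely supported sequence, let $X\geq0$, and for $b|P(z)$ write
$$\sum_{b|f(n)}\xi_n=X\frac{\rho(b)}b+r(b).$$
Put
$$R=\twosum{b<D}{b|P(z)}|r(b)|,\qquad T^\pm=\sum_{b\in\mathcal B^\pm}\twosum{b|f(n)}{(f(n),P(p(b)))=1}\xi_n.$$
If $D=z^s$, with $s\geq2$ fixed and $z\rightarrow\infty$, then
\begin{align*}
\sum_{(f(n),P(z))=1}\xi_n&\leq XV(z)(F^+(s)+o(1))+R-T^+,\\
\sum_{(f(n),P(z))=1}\xi_n&\geq XV(z)(F^-(s)+o(1))-R+T^-.
\end{align*}
Here the $o(1)$ terms do not depend on $\xi_n$, and $F^\pm$ are the functions of the linear sieve. For $2\leq s\leq3$ they are
$$F^+(s)=\frac{2e^\gamma}s,\qquad F^-(s)=\frac{2e^\gamma\log(s-1)}s.$$
\end{lem}

\begin{proof}
Let $N|P(z)$. Group the divisors of $N$ outside $\mathcal D^\pm$ according to the first condition which they fail. This gives
$$\sum_{b|N}\mu(b)=\twosum{b|N}{b\in\mathcal D^\pm}\mu(b)\mp\#\{b\in\mathcal B^\pm:b|N,\ (N,P(p(b)))=1\}.$$
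Take $N=(f(n),P(z))$, multiply by $\xi_n$ and sum over $n$. All elements of $\mathcal D^\pm$ are less than $D$. The result now follows from the standard estimates
\begin{align*}
\sum_{b\in\mathcal D^+}\frac{\mu(b)\rho(b)}b&\leq V(z)(F^+(s)+o(1)),\\
\sum_{b\in\mathcal D^-}\frac{\mu(b)\rho(b)}b&\geq V(z)(F^-(s)+o(1)),
\end{align*}
for which see Iwaniec \cite{iwaniecrosser} or Friedlander and Iwaniec \cite[Chapters 11 and 12]{fi}.
\end{proof}

We first apply this with $\xi_n$ the indicator function of $1\leq n\leq x$, with $X=x$, and with
$$D_0=\frac{x}{(\log x)^{d+1}},\qquad z_0=D_0^{1/2}.$$
Then $|r(b)|\leq\rho(b)\leq d^{\omega(b)}$, so $R\ll x(\log x)^{-2}$. Since $F^-(2)=0$ and $F^+(2)=e^\gamma$ we obtain
\begin{equation}\label{sandwich}
T^-+o\left(\frac x{\log x}\right)\leq S(x,z_0)\leq(2+o(1))\frac{\fs x}{\log x}-T^+.
\end{equation}
From now on $\mathcal B^\pm$ and $T^\pm$ refer to this application. Our task is to show that $T^\pm\gg\fs x/\log x$.

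Fix an integer $J\geq d(d+3)$ and put
$$\eta=4^{-J},\qquad\kappa=\frac{\eta}{24J},\qquad Y=x^{1/(2d+J+3)}.$$
Note that $J\geq\max(4d,2d+3)$, so that $x\leq Y^{2J}$. We use three sets of moduli.
\begin{enumerate}
\item $\mathcal P$ is the set of primes in $(Y^{2d},Y^{2d(1+\kappa)}]$.
\item $\mathcal M$ is the set of products of $J$ distinct primes from $(Y^{1+\kappa},Y^{1+2\kappa}]$.
\item $\mathcal Q$ is the set of primes in $(Y,Y^{1+\kappa}]$.
\end{enumerate}

\begin{lem}\label{boundary}
Let $x$ be large and let $p\in\mathcal P$, $m\in\mathcal M$ and $q\in\mathcal Q$. Then $pmq\in\mathcal B^-$ if $J$ is even, and $pmq\in\mathcal B^+$ if $J$ is odd.
\end{lem}

\begin{proof}
The integer $pmq$ has $k=J+2$ prime factors, of which $p$ is the largest and $q$ the smallest. Condition (\ref{rosser}) fails for $r=k$, because
$$pmq^3>Y^{2d+J+3}=x>D_0.$$
It holds for $r=1$, because $p^3\leq Y^{6d+1}\leq x/Y<D_0$. This also shows that $p<z_0$. If $2\leq r\leq J$ then the left side of (\ref{rosser}) is at most
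$$Y^{(2d+J+1)(1+2\kappa)}\leq Y^{2d+J+2}=x/Y<D_0.$$
This covers every $r<k$ with the parity of $k$.
\end{proof}

Fix a smooth function $\Phi$, supported in $[\frac12,1]$, with $0\leq\Phi\leq1$ and $\int\Phi=\frac14$. Define
$$\zeta_n=\Phi(n/x)\,\#\{(p,m)\in\mathcal P\times\mathcal M:pm|f(n)\}$$
and
$$T(J)=\sum_{q\in\mathcal Q}\twosum{q|f(n)}{(f(n),P(q))=1}\zeta_n.$$
By the last lemma,
\begin{equation}\label{parity}
T^-\geq T(J)\quad(J\text{ even}),\qquad T^+\geq T(J)\quad(J\text{ odd}).
\end{equation}
Let $\mathcal W$ be the set of squarefree $w\leq Y^{3+5\kappa}$ with no prime factor above $Y^{1+\kappa}$. Any such $w$ is coprime to the elements of $\mathcal P$ and $\mathcal M$. For $w\in\mathcal W$ we define $R(w)$ by
$$\sum_{w|f(n)}\zeta_n=Z\frac{\rho(w)}w+R(w),\qquad Z=\frac x4\sum_{p\in\mathcal P}\frac{\rho(p)}p\sum_{m\in\mathcal M}\frac{\rho(m)}m.$$

For each $q\in\mathcal Q$, apply the lower bound of Lemma \ref{sieve} to the sequence $\zeta_n$ restricted to $q|f(n)$. We take $z=q$ and $s=2+\kappa$, and drop the boundary terms. The remainders are the numbers $R(qb)$ with $b|P(q)$ and $b<q^{2+\kappa}$. Each product $qb$ lies in $\mathcal W$, and it determines $q$ as its largest prime factor. Hence
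\begin{equation}\label{secondsieve}
T(J)\geq(F^-(2+\kappa)+o(1))Z\sum_{q\in\mathcal Q}\frac{\rho(q)}qV(q)-\sum_{w\in\mathcal W}|R(w)|.
\end{equation}
The main term is positive. The difficulty lies in the remainder, since the moduli $pmw$ can exceed $x$. They do, however, satisfy
\begin{equation}\label{size}
pmw\leq Y^{2d(1+\kappa)+J(1+2\kappa)+3+5\kappa}\leq x^{1+2\kappa}.
\end{equation}

\section{An Estimate for Short Exponential Sums}\label{shortsec}

We use Weil's bound in the following form; see for example \cite{cp}. If $\ell$ is prime and $G\in\F_\ell(T)$ is non-constant, with numerator and denominator of degree at most $n<\ell$, then
\begin{equation}\label{weil}
\twosum{t\in\F_\ell}{G(t)\ne\infty}e_\ell(G(t))\ll_n\ell^{1/2}.
\end{equation}

\begin{lem}\label{short}
Let $\ell_0,\ldots,\ell_r$ be distinct primes in $(Y,Y^{5/4}]$, with $r<2J$. For $1\leq i\leq r$ let $U_i$ be a function on $\Z$ of period $\ell_i$ with $|U_i|\leq1$. Let $A,N\in\F_{\ell_0}[T]$ satisfy $A\ne0$ and $\deg A<\deg N=d$. Put
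$$U_0(t)=e_{\ell_0}\left(A(t)\overline{N(t)}\right),$$
interpreted as $0$ when $N(t)=0$ in $\F_{\ell_0}$. If $L\geq Y^2$ and $I$ is an interval of length at most $L$ then
$$\sum_{t\in I}U_0(t)U_1(t)\ldots U_r(t)\ll LY^{-\eta}.$$
\end{lem}

\begin{proof}
We may assume that $Y$ is large. Let $H=[Y^{1/2}]$, so that $H\ell_i\leq L$ and $H<\ell_0$. Suppose that $|U|,|W|\leq1$ and that $U$ has period $\ell_i$. Then
$$H\sum_{t\in I}U(t)W(t)=\sum_{t\in\Z}U(t)\twosum{1\leq j\leq H}{t+j\ell_i\in I}W(t+j\ell_i).$$
Only $O(L)$ values of $t$ contribute, so Cauchy's inequality gives
$$\left|\frac1L\sum_{t\in I}U(t)W(t)\right|^2\ll\frac1H+\max_{1\leq j<H}\left|\frac1L\sum_{t,\,t+j\ell_i\in I}W(t+j\ell_i)\overline{W(t)}\right|.$$
Differencing preserves the period of each remaining factor. We may therefore use this inequality for $i=1,\ldots,r$ in turn, removing the factor of period $\ell_i$ at the $i$th step. If $\Sigma$ is the sum in the lemma, the outcome is
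\begin{equation}\label{differenced}
\left|\frac\Sigma L\right|^{2^r}\ll\frac1H+\left|\frac1L\sum_{t\in I'}U^*(t)\right|.
\end{equation}
Here $I'$ is a subinterval of $I$, and $U^*$ is obtained by differencing $U_0$ with steps $v_i=j_i\ell_i$ for some $1\leq j_i<H$. No $v_i$ is divisible by $\ell_0$.

The function $U^*$ has period $\ell_0$. Outside $O(1)$ residue classes it equals $e_{\ell_0}(G^*(t))$, where $G^*$ is obtained from $A/N$ by the operations
$$G(T)\mapsto G(T+v_i)-G(T).$$
Suppose that $G$ is non-zero, vanishes at infinity and has fewer than $\ell_0$ poles in $\overline\F_{\ell_0}$. Its set of poles is then non-empty, and too small to be invariant under translation by $v_i$. Hence $G(T+v_i)-G(T)$ is again non-zero, and it vanishes at infinity. All the denominators which occur have degree at most $2^rd<\ell_0$. By induction $G^*$ is non-zero and vanishes at infinity, so it is non-constant.

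Splitting $I'$ into complete periods and using (\ref{weil}), we find that
$$\frac1L\sum_{t\in I'}U^*(t)\ll\ell_0^{-1/2}+\frac{\ell_0}L\ll Y^{-1/2}.$$
Thus (\ref{differenced}) gives $\Sigma\ll LY^{-2^{-r-1}}$. This suffices, since $r+1\leq2J$.
\end{proof}

\section{An Estimate for $R(w)$}

Let $\theta$ be a root of the monic polynomial $a^{d-1}f(X/a)$, and let $K=\Q(\theta)$. For $u\in\Z[\theta]$ write $N_u(T)=N_{K/\Q}(T+u)$, a monic integer polynomial of degree $d$. Let $\Delta_u$ be the absolute value of the determinant of $1,u,\ldots,u^{d-1}$ with respect to the basis $1,\theta,\ldots,\theta^{d-1}$. If $\Delta_u\ne0$ then, by Cramer's rule, there is a unique $g_u\in\Z[T]$ of degree less than $d$ with
\begin{equation}\label{gdef}
g_u(u)=\Delta_u\theta.
\end{equation}

\begin{lem}[{Lee \cite[Lemma 3.1]{lee}}]\label{param}
Let $B$ be large, let $p\in(B^d,2B^d]$ be prime and let $f(r)\equiv0\pmod p$. Then there are integers $t,j$ and an element $u=u_1\theta+\ldots+u_{d-1}\theta^{d-1}$ of $\Z[\theta]$ such that
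$$|t|,|u_i|\leq2B,\qquad N_u(t)=jp,\qquad0<|j|\ll1.$$
Moreover $\Delta_u\ne0$, and
$$a\Delta_ur\equiv g_u(-t)\pmod p,\qquad\Delta_u+|g_u(-t)|\ll B^{d(d-1)/2}.$$
\end{lem}

\begin{proof}
The map $\theta\mapsto ar$ defines a ring homomorphism $\Z[\theta]\rightarrow\F_p$. By the pigeonhole principle its kernel contains a non-zero element $t+u$ whose coefficients are at most $p^{1/d}$ in modulus. The kernel is an ideal of index $p$, so $N_u(t)$ is a non-zero multiple $jp$ of $p$. Since $N_u(t)\ll B^d$ we have $j\ll1$, and in particular $p\nmid j$.

The integer $jp$ is a $[K:\Q(u)]$th power, so $\Q(u)=K$ and $\Delta_u\ne0$. Applying the homomorphism to (\ref{gdef}) gives the congruence. Finally, the coordinates of $u^i$ are $O(B^i)$. Hence $\Delta_u\ll B^{d(d-1)/2}$, and the coefficient of $T^i$ in $g_u$ is $O(B^{d(d-1)/2-i})$.
\end{proof}

\begin{lem}\label{bilinear}
Suppose that $Y^2\leq B\leq Y^{2+2\kappa}$, that $M\geq Y^J$ and that $0<|h|<Y$. Let $w\in\mathcal W$, and let $r_0$ be a root of $f$ modulo $w$. If $|\alpha_p|,|\beta_m|\leq1$ then
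$$\twosum{p\in\mathcal P}{B^d<p\leq2B^d}\ \twosum{m\in\mathcal M}{M<m\leq2M}\alpha_p\beta_m\sum_\nu e\left(\frac{h\nu}{pmw}\right)\ll B^dMY^{-\eta/2},$$
where $\nu$ runs over the roots of $f$ modulo $pmw$ with $\nu\equiv r_0\pmod w$.
\end{lem}

\begin{proof}
We may assume that $Y$ is large. A root $\nu$ corresponds to a root $r$ modulo $p$ together with a root $s$ modulo $m$. For each $p$ and $m$ there are $O(1)$ of these. To each pair $(p,r)$ we attach one triple $(t,u,j)$ from Lemma \ref{param}. There are $O(B^{d-1})$ possible pairs $(u,j)$.

We begin by removing some terms. Each $\Delta_u$ has $O(1)$ prime factors above $Y$. Hence only $O(B^{d-1})$ pairs $(p,r)$ have $p|\Delta_u$, and for each $u$ only $O(M/Y)$ of the integers $m$ have $(m,\Delta_u)>1$. The terms of these two kinds contribute $O(B^dM/Y)$. For the remaining terms, $(t,u,j)$ determines both $p$ and $r$. It is therefore enough to fix $(u,j)$ and to show that the corresponding terms contribute $O(BMY^{-\eta/2})$.

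We omit the subscript $u$ and put $E=a\Delta w$. Then $p$, $m$ and $E$ are pairwise coprime. Since $J\geq d(d-1)+8$ we have
\begin{equation}\label{Ebound}
E\ll B^{d(d-1)/2}Y^4\leq Y^{d(d-1)+5}\leq M/Y.
\end{equation}
By Lemma \ref{param} the number
$$y=\frac{a\Delta\nu-g(-t)}p$$
is an integer, and
$$\frac{h\nu}{pmw}=\frac{hy}{Em}+\frac{hg(-t)}{Epm}.$$
The last term is $O(B^{-d})$, so it may be dropped with an acceptable error. The integer $y$ satisfies
$$py\equiv a\Delta r_0-g(-t)\pmod E,\qquad py\equiv a\Delta s-g(-t)\pmod m.$$
We also have $jp=N(t)$ and $(j,m)=1$. The Chinese Remainder Theorem now gives
$$e\left(\frac{hy}{Em}\right)=e_E\left(h\overline{pm}\,(a\Delta r_0-g(-t))\right)W_{m,s}(t),$$
where
$$W_{m,s}(t)=e_m\left(hj\overline E\,(a\Delta s-g(-t))\overline{N(t)}\right).$$
We extend this definition to all integers $t$, taking $W_{m,s}(t)=0$ when $(N(t),m)>1$.

The factor of modulus $E$ depends only on $t$ and on the class of $m$ modulo $E$. The sum to be estimated is therefore at most
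\begin{equation}\label{classes}
\twosum{b\bmod E}{(b,E)=1}\ \sum_{|t|\leq2B}\left|\sum_{m\equiv b\ (\mathrm{mod}\ E)}\beta_m\sum_sW_{m,s}(t)\right|,
\end{equation}
where $m$ still runs over $\mathcal M\cap(M,2M]$.

We claim that if $m\ne m'$ are both coprime to $E$ then
\begin{equation}\label{correlation}
\sum_{|t|\leq2B}W_{m,s}(t)\overline{W_{m',s'}(t)}\ll BY^{-\eta}.
\end{equation}
To see this, write $W_{m,s}(t)$ as the product over the primes $\ell|m$ of
$$e_\ell\left(A_\ell(t)\overline{N(t)}\right),\qquad A_\ell(T)=hj\,\overline{(Em/\ell)}\,(a\Delta s-g(-T)).$$
Here $\ell\nmid hj$, since $\ell>Y$. If $g$ were constant modulo $\ell$ then, by (\ref{gdef}), $\Delta\theta$ would be congruent to a rational integer modulo $\ell\Z[\theta]$. As $d\geq2$, this would force $\ell|\Delta$. Thus $A_\ell$ is a non-zero polynomial modulo $\ell$, of degree less than $d$. Both $m$ and $m'$ have exactly $J$ prime factors, so some prime $\ell_0$ divides $m$ but not $m'$. At most $2J-1$ other primes divide $mm'$, and (\ref{correlation}) follows from Lemma \ref{short} with $L=5B$.

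By (\ref{Ebound}), each class $b$ contains $O(M/E)$ of the integers $m$. We apply Cauchy's inequality to the sum over $t$ in (\ref{classes}), estimating the terms $m=m'$ trivially and the others by (\ref{correlation}). This shows that (\ref{classes}) is
$$\ll EB^{1/2}\left(\frac{BM}E+\frac{BM^2}{E^2}Y^{-\eta}\right)^{1/2}\ll B(EM)^{1/2}+BMY^{-\eta/2}.$$
By (\ref{Ebound}) the first term is $O(BMY^{-1/2})$, and the lemma follows.
\end{proof}

We can now estimate the remainder in (\ref{secondsieve}).

\begin{lem}\label{remainder}
We have
$$\sum_{w\in\mathcal W}|R(w)|\ll xY^{-\eta/4}(\log x)^3.$$
\end{lem}

\begin{proof}
Write $Q=pmw$ and $\hat\Phi(v)=\int\Phi(y)e(-vy)\,dy$. By Poisson summation,
$$R(w)=\sum_{p\in\mathcal P}\sum_{m\in\mathcal M}\frac xQ\sum_{h\ne0}\hat\Phi\left(\frac{hx}Q\right)\twosum{\nu\bmod Q}{f(\nu)\equiv0\ (\mathrm{mod}\ Q)}e\left(\frac{h\nu}Q\right).$$
If $|h|>x^{3\kappa}$ then (\ref{size}) gives $|h|x/Q\geq|h|^{1/3}$. By the rapid decay of $\hat\Phi$, such $h$ contribute $O(x^{-2})$ to $R(w)$. The remaining $h$ satisfy
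$$|h|\leq x^{3\kappa}\leq Y^{6J\kappa}=Y^{\eta/4}.$$

Divide the sums over $p$ and $m$ into $O((\log x)^2)$ blocks $B^d<p\leq2B^d$, $M<m\leq2M$, with $B$ and $M$ as in Lemma \ref{bilinear}. In such a block,
$$\frac xQ\hat\Phi\left(\frac{hx}Q\right)=\int_0^{x/(B^dMw)}\Phi\left(\frac{ypmw}x\right)e(-hy)\,dy.$$
By Mellin inversion there is a fixed integrable function $\phi$ such that
$$\Phi(v)=\int_{-\infty}^\infty\phi(\tau)v^{i\tau}\,d\tau\qquad(v>0).$$
This separates $p$ from $m$. We apply Lemma \ref{bilinear}, with $\alpha_p=p^{i\tau}$ and $\beta_m=m^{i\tau}$, to each $h$ and to each of the $\rho(w)$ roots $r_0$. The block then contributes
$$\ll Y^{\eta/4}\cdot\frac x{B^dMw}\cdot\rho(w)B^dMY^{-\eta/2}=xY^{-\eta/4}\frac{\rho(w)}w.$$
Finally, (\ref{mertens}) gives $\sum_{w\in\mathcal W}\rho(w)/w\ll\log x$.
\end{proof}

\section{Proof of Theorems \ref{lowerthm} and \ref{upperthm}}

We first evaluate the main term in (\ref{secondsieve}). By (\ref{mertens}), the sums of $\rho(p)/p$ over $\mathcal P$ and over $\mathcal Q$ both tend to $\log(1+\kappa)$. Products with a repeated prime are negligible, so we also have
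$$\sum_{m\in\mathcal M}\frac{\rho(m)}m=\frac1{J!}\left(\log\frac{1+2\kappa}{1+\kappa}\right)^J+o(1).$$
Each of these logarithms exceeds $\kappa/2$. For $q\in\mathcal Q$ and large $x$,
$$V(q)\geq\frac{e^{-\gamma}\fs}{\log x},\qquad F^-(2+\kappa)=\frac{2e^\gamma\log(1+\kappa)}{2+\kappa}.$$
The remainder in (\ref{secondsieve}) is $o(x/\log x)$ by Lemma \ref{remainder}. Since $\frac14\cdot\frac2{2+\kappa}>\frac15$, we conclude that for large $x$
\begin{equation}\label{Tbound}
T(J)\geq\delta_J\frac{\fs x}{\log x},\qquad\delta_J=\frac{(\kappa/2)^{J+3}}{5\cdot J!}.
\end{equation}

We use this for $J=d(d+3)$, which is even, and for $J=d(d+3)+1$. Let $\delta$ be the smaller of the two values of $\delta_J$, and set $c=\delta/12$. Then $c$ depends only on $d$, we have $c<\frac1{20}$, and $\log(1/c)$ is at most an absolute multiple of $d^4$. Combining (\ref{sandwich}), (\ref{parity}) and (\ref{Tbound}) gives
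\begin{equation}\label{final}
(12c+o(1))\frac{\fs x}{\log x}\leq S(x,z_0)\leq(2-12c+o(1))\frac{\fs x}{\log x}.
\end{equation}
Only $O(x^{1/2})$ integers $n$ have $|f(n)|<z_0$, so $\pi_f(x)\leq S(x,z_0)+O(x^{1/2})$. Theorem \ref{upperthm} follows.

For Theorem \ref{lowerthm} we must also remove the primes $p$ with $z_0\leq p<x^{1/2+c}$. For each of them, apply the upper bound of Lemma \ref{sieve} to the integers $n\leq x$ with $p|f(n)$, taking $z=x^{1/5}$ and $s=2$. The number of such $n$ counted by $S(x,z_0)$ is then at most
$$(5+o(1))\frac{\rho(p)}p\cdot\frac{\fs x}{\log x}+O\left(x^{2/5}(\log x)^d\right).$$
By (\ref{mertens}), the sum of $\rho(p)/p$ over these primes tends to $\log(1+2c)\leq2c$. The error terms sum to $o(x/\log x)$, since $c<\frac1{20}$. We deduce from (\ref{final}) that
$$S(x,x^{1/2+c})\geq(12c-10c+o(1))\frac{\fs x}{\log x},$$
which proves Theorem \ref{lowerthm}.

The same argument improves the linear sieve at every fixed $s\geq2$. Take $z=D_0^{1/s}$, and use two consecutive values of $J$ exceeding both $d(d+3)$ and $4ds$. All the primes in $\mathcal P$ are then less than $z$, so Lemma \ref{boundary} continues to hold. Lemma \ref{sieve} and (\ref{Tbound}) give a $c'=c'(d,s)>0$ such that, for large $x$,
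$$F^-(s)+c'\leq\frac{S(x,z)}{xV(z)}\leq F^+(s)-c'.$$

\end{document}
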